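\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ro}{\mathrm{Ro}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{On the Navier-Stokes equations near a rigid rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a viscous incompressible fluid in a rapidly spinning Lipschitz container of revolution whose walls rotate at slightly different rates. This is the problem of Proudman and Stewartson, and it includes spherical Couette flow. Let $E$ be the Ekman number and $\Ro$ the Rossby number. For $\Ro\le cE^{3/4}$ we prove that the three-dimensional Navier-Stokes equations have exactly one equilibrium, and that it is exponentially stable. An unstable equilibrium in a cylinder shows that the exponent $3/4$ is optimal. For $\Ro\le cE^{7/8}$ the equilibrium attracts every Leray-Hopf solution. In both ranges the Reynolds number $\Ro/E$ may tend to infinity.
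\end{abstract}
\maketitle

\section{Introduction}
Let $D\subset\R^3$ be a bounded Lipschitz domain that is invariant under rotations about the vertical axis, and suppose that every component of $\R^3\setminus\overline D$ meets this axis. Balls, spherical shells, cylinders, annular tanks and solid tori are of this kind. We write $x=(x',z)$, denote cylindrical coordinates by $(r,\vartheta,z)$, and set $Jv=e_3\times v$ and $X=Jx=re_\vartheta$.

The container is filled with a fluid of viscosity $1$ and spins with angular velocity $\Omega/2$. Its wall has an additional axisymmetric angular velocity $\varpi$. In the rotating frame the velocity satisfies
\begin{equation}\label{NS}
\begin{aligned}
\partial_tu+u\cdot\nabla u-\Delta u+\Omega Ju+\nabla\pi&=0&&\text{in }D,\\
\dv u&=0&&\text{in }D,\\
u&=\varpi X&&\text{on }\partial D,\\
u(0)&=u_0&&\text{in }D.
\end{aligned}
\end{equation}
The size $R$ of $\varpi$ is the Reynolds number. The Ekman and Rossby numbers are $E=1/\Omega$ and $\Ro=R/\Omega$. Throughout, $\Omega$ is large and
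\[
\eps=\Omega^{-1},\qquad \delta=\Omega^{-1/2},\qquad \ell=\Omega^{-1/4}.
\]

Proudman \cite{Pro} and Stewartson \cite{St1,St2} analyzed the steady linearized problem by formal asymptotics. The flow has Ekman layers of width $\delta$ at the wall, and nested vertical shear layers, the widest of which has width $\ell$. Experiments and asymptotic models show that the shear layers become unstable as $\Ro$ grows, and between flat lids the predicted threshold is $\Ro\sim E^{3/4}$, see \cite{HT,Bus,SC}. The question treated here is whether, below this threshold, the full system \eqref{NS} has a unique and stable equilibrium.

Fix a compact set $\Gamma\subset\partial D$ that is contained in finitely many graphs $z=f(x')$ of Lipschitz functions on $\R^2$. We call $\varpi$ \emph{admissible of size $R$} if
\begin{equation}\label{adm}
\varpi=\varpi_0+\varpi_1,\qquad
|\varpi_0|+\ell|\nabla\varpi_0|+\ell^2|\nabla^2\varpi_0|\le R,\qquad
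|\varpi_1|+\delta\operatorname{Lip}\varpi_1\le R,
\end{equation}
where $\varpi_0\in C^2(\R^3)$ depends only on $r$, and $\varpi_1$ is an axisymmetric function on $\partial D$ that vanishes outside $\Gamma$. The data may depend on $\Omega$. In particular, on $\Gamma$ they may have jumps that are smoothed only at the Ekman scale.

Our starting point is an idea in the work of Pr\"uss, Simonett and Wilke \cite{PSW} on fluids on closed surfaces. A Killing field is an equilibrium, and the terms obtained by linearizing at it drop out of the energy balance, however large the field is. Stability then depends on which perturbations can escape dissipation. Here the Killing field is $\Omega X/2$, and in the rotating frame its linearization is the Coriolis term. The equilibrium we seek is only close to a Killing field, so it does feed energy to perturbations. We show that, on time average, a perturbation gains at most $CR\ell$ times what it dissipates. No expansion of the boundary layers is needed.

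\medskip
The paper is organized as follows. Section 2 contains the energy inequality and a quantitative form of the Taylor-Proudman theorem.

In Section 3 we construct an axisymmetric equilibrium for $R\le c\Omega^{1/4}$, that is, for $\Ro\le cE^{3/4}$. We prove that there is no other equilibrium, symmetric or not, see Theorem \ref{thm:unique}.

In Section 4 we show that this equilibrium is exponentially stable in the same range, and that it attracts all Leray-Hopf solutions if $R\le c\Omega^{1/8}$, see Theorem \ref{thm:stable}. Theorem \ref{thm:unstable} provides unstable equilibria with $R\le C\Omega^{1/4}$. Two auxiliary lemmas are proved in the Appendix.

\medskip
Let us relate these results to earlier work. The energy method of Serrin \cite{Ser} does not see the Coriolis term. It requires a bounded Reynolds number, that is, $\Ro=O(E)$. We are not aware of an earlier uniqueness or stability theorem for \eqref{NS} that covers Stewartson layers at unbounded Reynolds number. Ekman layers between horizontal plates were justified by Grenier and Masmoudi \cite{GM} and, for large amplitudes, by Rousset \cite{Rou}. A cylinder with anisotropic viscosity is treated in \cite{BDG}. Vertical and spherical layers are discussed, at a formal level, among the perspectives in \cite{CDGG}. For the two-dimensional equations on a rapidly rotating sphere with a fixed body force, Wirosoetisno \cite{Wir} showed that the attractor is a single point.

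Several classical ideas enter the proofs. The time scale $\delta$ on which slow motions are damped is the spin-up time of Greenspan and Howard \cite{GH}. The cancellation used for fast motions is a local version of Greenspan's observation \cite{Gre} that inertial waves do not drive geostrophic flow at leading order. Extending the boundary data into a thin layer goes back to Hopf. That a large skew-symmetric term can enhance dissipation is the theme of \cite{CKRZ}. The unstable profile in Section 4 is a smoothed form of Rayleigh's triangular jet, see \cite{DR}.

\section{Energy balance and the Taylor-Proudman constraint}
We write $\|\cdot\|$ and $(\cdot|\cdot)$ for the norm and inner product of $L_2$, and
\[
V=\{v\in H^1_0(D)^3:\dv v=0\}.
\]
Since $D$ is Lipschitz, solenoidal test fields are dense in $V$, and functions in $H^1(\R^3)$ that vanish outside $D$ belong to $H^1_0(D)$. Functions on $D$, and their derivatives taken in $D$, are extended by zero. The constants $c$, $C$, and those implied by $\lesssim$, depend only on $D$ and $\Gamma$.

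An \emph{equilibrium} is a solenoidal field $U\in H^1(D)^3$ with trace $\varpi X$ such that
\begin{equation}\label{steady}
(\nabla U|\nabla\phi)+\Omega(JU|\phi)=(U\otimes U|\nabla\phi),\qquad\phi\in V.
\end{equation}
Let $Y\in H^1(D)^3$ be solenoidal with trace $\varpi X$. A \emph{Leray-Hopf solution} is a weak solution $u$ of \eqref{NS} such that $v=u-Y$ is weakly continuous in $L_2$, belongs to $L_{2,loc}([0,\infty);V)$, and satisfies
\begin{equation}\label{LH}
\tfrac12\|v(t_1)\|^2+\int_{t_0}^{t_1}\big[(\nabla u|\nabla v)+\Omega(Ju|v)+(u\cdot\nabla u|v)\big]dt\le\tfrac12\|v(t_0)\|^2
\end{equation}
for $t_0=0$ and almost every $t_0>0$, and all $t_1\ge t_0$. Note that $(u\cdot\nabla u|v)=(u\cdot\nabla Y|v)$. Two choices of $Y$ differ by an element of $V$, and testing the equation with this element shows that \eqref{LH} does not depend on the choice. It is classical that such solutions exist for every $u_0$ in the $L_2$-closure of $V$.

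If $U$ is an equilibrium, then $w=u-U$ satisfies, for $\phi\in V$,
\begin{equation}\label{pert}
\begin{gathered}
\tfrac{d}{dt}(w|\phi)+\Omega(Jw|\phi)+\cL(w,\phi)+(w\cdot\nabla w|\phi)=0,\\
\cL(w,\phi):=(\nabla w-U\otimes w-w\otimes U|\nabla\phi).
\end{gathered}
\end{equation}
With $Y=U$, inequality \eqref{LH} becomes
\begin{equation}\label{energy}
\tfrac12\|w(t_1)\|^2+\int_{t_0}^{t_1}\|\nabla w\|^2dt\le\tfrac12\|w(t_0)\|^2+\int_{t_0}^{t_1}(w\cdot\nabla w|U)\,dt .
\end{equation}
The Killing field has disappeared from \eqref{energy}. It acts through the identity
\begin{equation}\label{curl}
(JY|\curl\psi)=-(\partial_zY|\psi),\qquad \dv Y=0,\quad\psi\in C_c^\infty(D)^3 .
\end{equation}

To use \eqref{curl} with rough $\psi$ we need a smoothing operator. Let $d$ be the distance to $\R^3\setminus D$. For $0<s\le1$ choose a smooth axisymmetric cutoff $\chi_s$ with values in $[0,1]$, such that $\chi_s=0$ on $\{d\le2s\}$, $\chi_s=1$ on $\{d\ge4s\}$ and $|\nabla\chi_s|\lesssim1/s$. Let $\rho_s$ be a standard radial mollifier supported in $B(0,s)$, and set
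\[
S_s\theta=\rho_s*(\chi_s\theta),\qquad
K_sf(x)=\frac1s\int_{|x-y|<10s}\frac{|f(y)|}{|x-y|^2}\,dy .
\]
Then $S_s\theta$ is supported in $\{d\ge s\}$. The kernel of $K_s$ is symmetric, and by Young's inequality $\|K_sf\|+s^{1/2}\|K_sf\|_{L_3}\lesssim\|f\|$. Lemma \ref{lem:smooth} shows that for $\theta\in W^{1,1}_0(D)$
\begin{equation}\label{smooth}
\begin{aligned}
|\theta-S_s\theta|+\sum_{j=1}^3s^j|\nabla^jS_s\theta|&\lesssim sK_s\nabla\theta&&\text{a.e. in }\R^3,\\
|\theta|&\lesssim sK_s\nabla\theta&&\text{a.e. in }\{d\le5s\}.
\end{aligned}
\end{equation}
In particular $\|\theta\|_{L_2(d\le5s)}\lesssim s\|\nabla\theta\|$, and hence $\|\nabla S_s\theta\|_{L_\infty}\lesssim s^{-3/2}\|\nabla\theta\|$.

\begin{proposition}\label{pro:TP}
Let $Y\in H^1(D)^3$ be solenoidal. Suppose that $H\in L_2(D)$, $H\ge|\nabla Y|$, and
\[
\Omega|(JY|\phi)|\le\int H\big(|\nabla\phi|+\delta^{-1}|\phi|\big)dx,\qquad\phi\in V.
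\]
Then, for all vector fields $\theta\in W^{1,1}_0(D)\cap L_2(D)$,
\[
|(\partial_zY|\theta)|\lesssim\delta\int (K_\delta H)\,|\nabla\theta|\,dx .
\]
\end{proposition}
\begin{proof}
Split $\theta=(\theta-S_\delta\theta)+S_\delta\theta$ and apply \eqref{curl} to the second part. This gives
\[
|(\partial_zY|\theta)|\lesssim\int H\big(|\theta-S_\delta\theta|+\delta^2|\nabla^2S_\delta\theta|+\delta|\nabla S_\delta\theta|\big)dx .
\]
Now use \eqref{smooth} and the symmetry of $K_\delta$.
\end{proof}

\section{Existence and uniqueness of equilibria}
\subsection{The linear problem}
We first show that the steady axisymmetric problem is localized in $r$ at the scale $\ell$. For $a\ge\ell$ and $0<\gamma\le1$ let $\eta=\eta_a(r)=e^{-\gamma q(r)/\ell}$, where $q$ is a mollification of $|\max(r,2\ell)-a|$ with radius $\ell$. Then $\eta$ is constant for $r\le\ell$ and comparable to $e^{-\gamma|r-a|/\ell}$, and
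\[
\ell|\eta'|+\ell^2|\eta''|\lesssim\gamma\eta,\qquad\|\eta K_\delta f\|\lesssim\|\eta f\|.
\]
For axisymmetric $Y\in H^1(D)^3$ with radial component $Y_r$ we define
\begin{gather*}
\|Y\|_a^2=\|\eta_a\nabla Y\|^2+\ell^{-2}\sup_z\int\eta_a^2|Y|^2dx'+\delta^{-2}\|\eta_aY_r\|^2,\\
[Y]=\sup_{a\ge\ell}\,(\ell/a^3)^{1/2}\|Y\|_a .
\end{gather*}

\begin{proposition}\label{pro:linear}
If $\gamma$ is small enough, the following holds. Let $f\in V'$ be invariant under rotations, with
\begin{equation}\label{major}
|\langle f,\phi\rangle|\le\int H\big(|\nabla\phi|+\ell^{-1}|\phi|\big)dx,\qquad\phi\in V,
\end{equation}
for some $H\in L_2(D)$. Then the unique $Z\in V$ with $(\nabla Z|\nabla\phi)+\Omega(JZ|\phi)=\langle f,\phi\rangle$ for all $\phi\in V$ is axisymmetric, and $\|Z\|_a\lesssim\|\eta_aH\|$ for all $a\ge\ell$.
\end{proposition}
\begin{proof}
Existence and uniqueness follow from the Lax-Milgram lemma, and uniqueness implies symmetry. Put $n=\|\eta\nabla Z\|+\|\eta H\|$. The constants in this proof do not depend on $\gamma$.

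(i) Let $p(z)=\int\eta^2|Z|^2dx'$ and $P=\max p$. Given an interval $I$ of length $\delta$, let $\alpha(z)$ increase from $0$ to $1$ with $\alpha'=\delta^{-1}1_I$. For $\theta=\alpha\eta^2Z$ we have
\[
(\partial_zZ|\theta)=-\frac1{2\delta}\int_Ip\,dz,\qquad\|\eta^{-1}\nabla\theta\|\lesssim n+\ell^{-1}P^{1/2}.
\]
Proposition \ref{pro:TP}, with $H+|\nabla Z|$ in place of $H$, bounds the mean of $p$ over $I$ by $C(\delta n^2+\ell nP^{1/2})$. Moreover $\int_I|p'|\le2\ell nP^{1/2}$. As $I$ is arbitrary,
\[
P\lesssim\ell^2n^2,\qquad\text{and therefore}\qquad\|\eta Z\|\lesssim\ell n .
\]

(ii) By symmetry, $\eta^2Z_re_\vartheta\in V$ and $|\nabla(Z_re_\vartheta)|\le|\nabla Z|$. Testing with this field gives
\[
\Omega\|\eta Z_r\|^2\lesssim n(n+\ell^{-1}\|\eta Z\|)\lesssim n^2 .
\]

(iii) Let $A=-\int_{-\infty}^zZ_r\,dz$. Since $\dv Z=0$, we also have $rA=\int_0^rZ_3\,r\,dr$. Thus $rA$ is constant on each component of $\R^3\setminus\overline D$. The constant is zero, because the component meets the axis. Hence $A=0$ outside $D$, and $\|\eta A\|\lesssim\|\eta Z_r\|\lesssim\delta n$. For $r\ge\ell$ we have $|\nabla A|\lesssim|Z|+|A|/\ell$. The field
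\[
\phi=\eta^2Z+(\eta^2)'Ae_3
\]
belongs to $V$ and satisfies $JZ\cdot\phi=0$ pointwise. Furthermore,
\[
|\nabla\phi-\eta^2\nabla Z|\lesssim\gamma\eta^2(|Z|/\ell+|A|/\delta),\qquad
|\phi|/\ell\lesssim\eta^2(|Z|/\ell+|A|/\delta).
\]
Testing with $\phi$ yields $\|\eta\nabla Z\|^2\lesssim\gamma n^2+n\|\eta H\|$. For small $\gamma$ we conclude that $n\lesssim\|\eta H\|$. Together with (i) and (ii) this proves the assertion.
\end{proof}

From now on $\gamma$ is fixed.

\begin{lemma}\label{lem:form}
If $Z\in V$ is axisymmetric and $\varphi\in H^1(\R^3)$, then
\[
\|Z\varphi\|\lesssim[Z]\,(\|\varphi\|+\ell\|\nabla\varphi\|).
\]
\end{lemma}
\begin{proof}
For $a=\ell,2\ell,\dots$ we have $\sup_z\int_a^{a+\ell}|Z|^2dr\lesssim\ell[Z]^2$, as $D$ is bounded. On each radial segment $a\le r\le a+\ell$,
\[
\sup|\varphi|^2\lesssim\int_a^{a+\ell}(\ell^{-1}|\varphi|^2+\ell|\partial_r\varphi|^2)\,dr .
\]
Multiplying, integrating in $\vartheta$ and $z$, and summing over $a$ gives the estimate on $\{r\ge\ell\}$. On $\{r<\ell\}$ we use $\|\varphi\|_{L_6}\lesssim\|\nabla\varphi\|$ and $\|\eta_\ell Z\|_{L_3}\lesssim\|\nabla(\eta_\ell Z)\|\lesssim\ell[Z]$.
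\end{proof}

\subsection{The nonlinear problem}
Let $\Gamma_s$ be the closed $s$-neighborhood of $\Gamma$. We extend the positive and negative parts of $\varpi_1$ to $\R^3$ by $\sup_{y\in\partial D}(\varpi_1^\pm(y)-R|x-y|/\delta)_+$, and set
\[
B=\varpi_0X,\qquad b=\varpi_1X .
\]
Both fields are axisymmetric and solenoidal. The field $b$ is supported in $\Gamma_\delta$, and $|b|+\delta|\nabla b|\lesssim R(r+\ell)$. Every vertical line meets $\Gamma_{11\delta}$ in a set of length $\lesssim\delta$, and $\int\eta_a^2(r+\ell)^2dx'\lesssim a^3\ell$. Consequently
\begin{equation}\label{H0}
H_0:=R(r+\ell)(\ell^{-1}+\delta^{-1}1_{\Gamma_{11\delta}})1_D
\quad\text{satisfies}\quad\|\eta_aH_0\|^2\lesssim R^2a^3/\ell ,
\end{equation}
and $[b]\lesssim R$.

The hypothesis on $\varpi_0$ in the next result is weaker than \eqref{adm}. This will be needed in Subsection \ref{sub:inst}.

\begin{proposition}\label{pro:exist}
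There is $\kappa>0$ with the following property. Let $\varpi_1$ be as in \eqref{adm}, and suppose that on $D$
\[
\delta|\Delta B|\le R(r+\ell),\qquad R\ell+\ell^2|\varpi_0|+\ell^3|\nabla\varpi_0|\le\kappa .
\]
Then there is an axisymmetric equilibrium $U=B+b+Z$ with $Z\in V$ and $[Z]\lesssim R$.
\end{proposition}
\begin{proof}
The fields $JB$ and $B\cdot\nabla B$ are gradients of functions of $r$. For axisymmetric $Y=b+Z$ one has $B\cdot\nabla Y+Y\cdot\nabla B=2\varpi_0JY+r\varpi_0'Z_re_\vartheta$. Thus \eqref{steady} reads
\begin{equation}\label{fix}
\begin{aligned}
(\nabla Z|\nabla\phi)+\Omega(JZ|\phi)={}&(\Delta B|\phi)-(\nabla b|\nabla\phi)-\Omega(Jb|\phi)\\
&+(Y\otimes Y|\nabla\phi)-(2\varpi_0JY+r\varpi_0'Z_re_\vartheta|\phi).
\end{aligned}
\end{equation}
The first line on the right satisfies \eqref{major} with $H=CH_0$. For its last term this follows from $|\phi|\lesssim\delta K_\delta\nabla\phi$ on $\Gamma_\delta$. The second line satisfies \eqref{major} with
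\[
H=|Y|^2+2\ell|\varpi_0||Y|+\ell r|\varpi_0'||Z_r| .
\]
Let $[Z]\le C_1R$, where $C_1\ge1$. By Lemma \ref{lem:form} and $|b|\lesssim R$, every axisymmetric $Z'\in V$ satisfies
\begin{equation}\label{bil}
\big\|\eta_a|Y||Z'|\big\|\lesssim C_1R\ell\,\|Z'\|_a,
\qquad\text{and also}\qquad\big\|\eta_a|Y||b|\big\|\lesssim R\ell\,\|Y\|_a .
\end{equation}
The other two terms of $H$ have weighted norm $\lesssim\kappa\|Y\|_a$. The same estimates apply to differences. By Proposition \ref{pro:linear} and \eqref{H0}, the map defined by \eqref{fix} sends $0$ to a field of norm $\lesssim R$, and its Lipschitz constant on the ball $\{[Z]\le C_1R\}$ is $\lesssim C_1\kappa$. We choose $C_1$ large and then $\kappa$ small, and apply the contraction principle.
\end{proof}

\subsection{Multiplication by the equilibrium}
Until Subsection \ref{sub:inst}, $\varpi$ is admissible of size $R$ and $R\ell$ is small. Proposition \ref{pro:exist} then applies with $CR$ in place of $R$, and $U$ denotes the resulting equilibrium. Set
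\[
H_U=|\nabla U|+|U|^2,\qquad g=K_\delta H_U,\qquad\tilde U=\rho_\delta*U .
\]

\begin{lemma}\label{lem:U}
We have $\|H_U\|\lesssim R/\ell$ and
\begin{align}
\|U\varphi\|+\|\tilde U\varphi\|&\lesssim R(\|\varphi\|+\ell\|\nabla\varphi\|),&&\varphi\in H^1(\R^3),\label{U1}\\
\|g\varphi\|&\lesssim(R/\ell)\|\nabla\varphi\|,&&\varphi\in H^1_0(D).\label{U2}
\end{align}
\end{lemma}
\begin{proof}
For $U$, estimate \eqref{U1} follows from Lemma \ref{lem:form} and $|B|+|b|\lesssim R$. It passes to $\tilde U$, which is an average of translates of $U$.

Divide $\R^3$ into vertical columns $\mathcal C$ with square section of side $\ell$, and each column into cubes $Q$. Let $a$ be the maximum of $\ell$ and the distance of $\mathcal C$ from the axis. By symmetry and \eqref{bil}, the field $Y=b+Z$ satisfies
\[
\int_{\mathcal C\cap D}(|\nabla Y|^2+|Y|^4)\,dx\lesssim\frac\ell a\|Y\|_a^2\lesssim R^2 .
\]
Since $|\nabla B|+|B|^2\lesssim R/\ell$, we get $\|H_U\|_{L_2(\mathcal C)}\lesssim R$. Summation over the columns gives the first claim.

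As $10\delta<\ell$, we also obtain $\|g\|_{L_2(\mathcal C)}\lesssim R$ and $\|g\|_{L_3(Q)}\lesssim R/\ell$. Let $\varphi_Q$ be the mean of $\varphi$ over $Q\subset\mathcal C$. The Sobolev-Poincar\'e inequality and integration in $z$ give, respectively,
\[
\|g(\varphi-\varphi_Q)\|_{L_2(Q)}\lesssim(R/\ell)\|\nabla\varphi\|_{L_2(Q)},\qquad
|\varphi_Q|\lesssim\ell^{-1}\|\partial_z\varphi\|_{L_2(\mathcal C)} .
\]
Summing first over $Q\subset\mathcal C$ and then over $\mathcal C$ proves \eqref{U2}.
\end{proof}

\begin{lemma}\label{lem:T}
Let $\ell\le h\le1$ and $v,w\in H^1_0(D)^3$. Then $Tv:=\tilde U\otimes S_hv$ is smooth with compact support in $D$, and
\begin{itemize}
\item[(a)] $\|U\otimes v-Tv\|\lesssim Rh\|\nabla v\|$;
\item[(b)] $\|\nabla Tv\|+\delta\|\nabla^2Tv\|\lesssim(R/\ell)\min(\|\nabla v\|,h^{-1}\|v\|)$;
\item[(c)] $\big\||w||\nabla Tv|\big\|\lesssim(R/\ell)h^{-3/2}\|v\|\,\|\nabla w\|$.
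\end{itemize}
Moreover,
\begin{equation}\label{L}
|\cL(w,\phi)|\lesssim\|\nabla w\|\big(\|\nabla\phi\|+\delta^{-1}\|\phi\|\big),\qquad w,\phi\in V.
\end{equation}
\end{lemma}
\begin{proof}
On the support of $S_hv$ we have $d>10\delta$. There, by Lemma \ref{lem:smooth},
\[
|U-\tilde U|+\delta|\nabla\tilde U|+\delta^2|\nabla^2\tilde U|\lesssim\delta g .
\]
For (a), apply \eqref{U1} to $U\otimes(v-S_hv)$ and \eqref{U2} to $(U-\tilde U)\otimes S_hv$.

For (b), expand by the product rule. Use \eqref{U2} if a derivative falls on $\tilde U$ and \eqref{U1} otherwise, together with
\[
\|\nabla^jS_hv\|\lesssim h^{1-j}\min(\|\nabla v\|,h^{-1}\|v\|),\qquad j=1,2,3.
\]

The left side of (c) is at most $C\|gw\|\|S_hv\|_{L_\infty}+\||\tilde U||w|\|\,\|\nabla S_hv\|_{L_\infty}$. This suffices, since $\|\nabla^jS_hv\|_{L_\infty}\lesssim h^{-j-3/2}\|v\|$.

For \eqref{L}, take $h=\ell$, replace $U\otimes w$ by $Tw$ using (a), and integrate $(Tw|\nabla\phi)$ by parts using (b). The transposed term is treated alike. Note that $R\ell\le1$ and $R/\ell\le\delta^{-1}$.
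\end{proof}

We shall also use the decomposition $U=U_*+U_0$, where $U_*=(1-\chi_\delta)B+b$ and $U_0\in V$. The field $U_*$ is solenoidal and satisfies $|U_*|+\delta|\nabla U_*|\lesssim R$. Within $D$ it is supported in $\{d\le4\delta\}$, a set of volume $\lesssim\delta$. By \eqref{smooth}, for $v\in V$,
\begin{equation}\label{Ustar}
\begin{gathered}
\|\nabla U_*\|+\|\nabla U_0\|+\big\||U_*|^2\big\|\lesssim R/\ell,\qquad
|(v\cdot\nabla v|U_*)|\lesssim R\delta\|\nabla v\|^2,\\
\Omega|(JU_*|v)|+\Omega|(JU_0|v)|\lesssim(R/\ell)\|\nabla v\| .
\end{gathered}
\end{equation}
For the last term we have used $\Omega|(JU|v)|\le\|H_U\|\|\nabla v\|$, which follows from \eqref{steady}.

\subsection{Uniqueness}
Let $U+w$ be any equilibrium and put $N=\|\nabla w\|$. Then $w\in V$ is a time-independent solution of \eqref{pert}. A truncation allows us to estimate $w$ without assuming that it is small.

\begin{proposition}\label{pro:trunc}
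We have $\|w\|\lesssim\ell N(1+\delta N)$.
\end{proposition}
\begin{proof}
Let $\Phi_1$ be smooth and nondecreasing on $[0,\infty)$, equal to $t^2$ for $t\le1$ and constant for $t\ge2$. Set $\Phi(y)=\delta^{-2}\Phi_1(\delta|y|)$ for $y\in\R^3$. Then $|\Phi'|^2\lesssim\Phi\lesssim\delta^{-2}$ and $|\Phi''|\lesssim1$. With $I$ and $\alpha$ as in the proof of Proposition \ref{pro:linear}, let $\theta=\alpha\Phi'(w)$. We claim that
\begin{equation}\label{claim}
|w||\nabla S_\delta\theta|\lesssim\delta^{-1}(K_\delta\nabla w+K_\delta\nabla\theta).
\end{equation}
Fix $x$ and let $\bar w$ be the mean of $w$ over $B(x,10\delta)$. By \eqref{GT}, both $|w(x)-\bar w|$ and the mean of $|w-\bar w|$ over this ball are $\lesssim\delta K_\delta\nabla w(x)$. Since $|\nabla S_\delta\theta|\lesssim\delta^{-2}$, it remains to estimate $|\bar w||\nabla S_\delta\theta(x)|$. If $|\bar w|\le4/\delta$, we use \eqref{smooth}. Otherwise $|w-\bar w|\ge|\bar w|/2$ wherever $\theta\ne0$. Then $|\bar w||\theta|\lesssim\delta^{-1}|w-\bar w|$, and hence $|\bar w||\nabla S_\delta\theta(x)|\lesssim\delta^{-1}K_\delta\nabla w(x)$. This proves \eqref{claim}.

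We test \eqref{pert} with $\curl S_\delta\theta$. From \eqref{curl}, \eqref{smooth}, \eqref{L} and \eqref{claim} we obtain
\[
|(\partial_zw|\theta)|\lesssim\delta N(N+\|\nabla\theta\|).
\]
Let $p(z)=\int\Phi(w)\,dx'$ and $P=\max p$. Then
\[
(\partial_zw|\theta)=-\frac1\delta\int_Ip\,dz,\qquad
\|\nabla\theta\|\lesssim N+\ell^{-1}P^{1/2},\qquad
\int_I|p'|\,dz\lesssim\ell NP^{1/2}.
\]
As before, this implies $P\lesssim\delta N^2$. In each horizontal plane the set $\{|w|>1/\delta\}$ therefore has area $\lesssim\delta^3N^2$. The Faber-Krahn inequality in these planes gives
\[
\|(|w|-1/\delta)_+\|^2\lesssim\delta^3N^4 .
\]
Since also $\|\min(|w|,1/\delta)\|^2\lesssim P$, the assertion follows.
\end{proof}

\begin{theorem}\label{thm:unique}
There are $c,\Omega_0>0$, depending only on $D$ and $\Gamma$, such that the following holds. If $\Omega\ge\Omega_0$ and $\varpi$ is admissible of size $R\le c\Omega^{1/4}$, then \eqref{NS} has exactly one equilibrium $U\in H^1(D)^3$. It is axisymmetric.
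\end{theorem}
\begin{proof}
We have to show that $N=0$. By \eqref{U1} and Proposition \ref{pro:trunc},
\begin{equation}\label{Uw}
\|U\otimes w\|\lesssim R\ell N(1+\delta N).
\end{equation}
Testing \eqref{pert} with $w$ gives $N^2=(w\cdot\nabla w|U)$. Testing with $U_0$ and using \eqref{Ustar} gives $|(w\cdot\nabla w|U_0)|\lesssim(R/\ell)(N+\|U\otimes w\|)$. Hence
\[
N^2\lesssim R\delta N^2+(R/\ell)N+(R\ell)^2N^2 .
\]
For small $R\ell$ this yields $\delta N\lesssim R\ell\le1$. Now \eqref{Uw} implies
\[
N^2\le N\|U\otimes w\|\lesssim R\ell N^2,
\]
and so $N=0$.
\end{proof}

\begin{remark}
Let $U_{\rm lin}$ solve \eqref{steady} without the right-hand side. This is the flow studied in \cite{Pro,St1,St2}, and it is obtained by omitting the second line of \eqref{fix}. The proof of Proposition \ref{pro:exist} gives
\[
\|U-U_{\rm lin}\|\lesssim[U-U_{\rm lin}]\lesssim R^2\ell .
\]
Relative to $R$, the error of the linear theory is thus $O(\Ro\,E^{-3/4})$.
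\end{remark}

\section{Stability, instability and examples}
\subsection{The production of energy}
We estimate the last term in \eqref{energy} by separating slow and fast time frequencies. The slow part of $w$ is small compared with $\nabla w$. The fast part need not be small, but it exchanges little energy with a flow that is almost independent of $z$.

\begin{proposition}\label{pro:prod}
Let $\ell\le h\le\ell^{2/5}$. Let $w\in L_2((t_0,t_1);V)$ be a solution of \eqref{pert} that is weakly continuous in $L_2$ on $[t_0,t_1]$, and put
\[
M=\sup_{t_0\le t\le t_1}\|w(t)\|,\qquad\cN^2=\int_{t_0}^{t_1}\|\nabla w\|^2dt .
\]
If $M\le\Omega h^5$, then
\[
\Big|\int_{t_0}^{t_1}(w\cdot\nabla w|U)\,dt\Big|\lesssim Rh\,(\cN^2+M^2).
\]
\end{proposition}
\begin{proof}
We extend $w$ by zero to $t\in\R$ and write $\|\cdot\|_*$ for the norm of $L_2(\R\times D)$. Define
\[
\mathcal I(\psi)=\int_\R\big[(\curl w|\eps\partial_t\psi)+(\partial_zw|\psi)\big]dt .
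\]
Let $\psi$ be of class $H^1$ in time and smooth in space, with support in a fixed compact subset of $D$. Testing \eqref{pert} on $[t_0,t_1]$ with $\eps\curl\psi$, and using \eqref{curl} and \eqref{L}, we find
\begin{equation}\label{I}
\begin{aligned}
|\mathcal I(\psi)|\lesssim{}&\eps M\sup_t\|\nabla\psi\|+\delta\cN\big(\|\nabla\psi\|_*+\delta\|\nabla^2\psi\|_*\big)\\
&+\eps\iint|w||\nabla w||\nabla\psi|\,dx\,dt .
\end{aligned}
\end{equation}

Fix an even real function $\zeta\in C_c^\infty(-\frac12,\frac12)$ that equals $1$ near $0$. Let $\tau$ be the Fourier variable dual to $t$. We denote by $w_s$, $w_{ss}$ and $v$ the images of $w$ under the multipliers
\[
\zeta(\eps\tau),\qquad\zeta(\eps\tau)^2,\qquad\frac{1-\zeta(\eps\tau)}{i\eps\tau}.
\]
These are dilations of fixed functions in $H^1(\R)$, so their kernels are bounded in $L_1(\R)$. The three fields are therefore bounded by $CM$ in $L_\infty(\R;L_2)$ and by $C\cN$ in $L_2(\R;V)$. We have $w=w_s+\eps\partial_tv$. Since $\dv U=0$,
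\begin{equation}\label{split}
(w\cdot\nabla w|U)=(\curl w|w_s\times U)+(\curl w|\eps\partial_tv\times U).
\end{equation}

\emph{The slow part.} Let $\theta=zw_{ss}$. We integrate by parts in $t$ and in $x$, using $\curl(zw_s)=z\curl w_s+Jw_s$. This gives
\begin{align*}
\mathcal I(\theta)&=\int_\R\big[(\curl w_s|z\eps\partial_tw_s)+(\partial_zw_s|zw_s)\big]dt\\
&=-\tfrac12\int_\R(\eps\partial_tw_s|Jw_s)\,dt-\tfrac12\|w_s\|_*^2 .
\end{align*}
As $\|\eps\partial_tw_s\|_*\le\frac12\|w_s\|_*$, it follows that $\|w_s\|_*^2\le4|\mathcal I(\theta)|$.

Take $\psi=S_{h^2}\theta$. We have $\|\nabla\theta\|_*+\|\eps\partial_t\nabla\theta\|_*\lesssim\cN$, so \eqref{smooth} gives $|\mathcal I(\theta-\psi)|\lesssim h^2\cN^2$. Since $h^2\ge\delta$, estimate \eqref{I} yields
\[
|\mathcal I(\psi)|\lesssim\eps h^{-2}M^2+\delta\cN^2+\eps h^{-3}M\cN^2\lesssim h^2(\cN^2+M^2).
\]
Hence $\|w_s\|_*\lesssim h(\cN+M)$. By \eqref{U1}, the integral of the first term in \eqref{split} is $\lesssim Rh\,\cN(\cN+M)$.

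\emph{The fast part.} Now take $\psi=S_hv\times\tilde U$, whose components are combinations of those of $Tv$. By Lemma \ref{lem:T}(a), applied to $v$ and to $\eps\partial_tv=w-w_s$,
\[
\int_\R(\curl w|\eps\partial_tv\times U)\,dt=\mathcal I(\psi)-\int_\R(\partial_zw\times v|U)\,dt+O(Rh\cN^2).
\]
By \eqref{I} and Lemma \ref{lem:T}(b),(c),
\[
|\mathcal I(\psi)|\lesssim\frac R\ell\big(\eps h^{-1}M^2+\delta\cN^2+\eps h^{-3/2}M\cN^2\big)\lesssim Rh(\cN^2+M^2).
\]
Here we used $\eps M\le h^5$ and $h^{5/2}\le\ell$.

The operator $w\mapsto v$ is skew-adjoint in $t$ and commutes with $\partial_z$. Therefore
\[
\int_\R\partial_zw\times v\,dt=\int_\R w\times\partial_zv\,dt=\tfrac12\partial_z\int_\R w\times v\,dt .
\]
By \eqref{steady}, Proposition \ref{pro:TP} applies to $U$ with $H=H_U$. Together with \eqref{U2} it gives
\begin{align*}
\Big|\int_\R(\partial_zw\times v|U)\,dt\Big|&=\frac12\Big|\int_\R(\partial_zU|w\times v)\,dt\Big|\\
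&\lesssim\delta\iint g\big(|w||\nabla v|+|v||\nabla w|\big)dx\,dt\lesssim R\ell\cN^2 .
\end{align*}
This completes the proof.
\end{proof}

\begin{theorem}\label{thm:stable}
There are $c,C,\beta,\Omega_0>0$, depending only on $D$ and $\Gamma$, such that the following holds. Let $\Omega\ge\Omega_0$, let $\varpi$ be admissible of size $0<R\le c\Omega^{1/4}$, and let $U$ be the equilibrium of Theorem \ref{thm:unique}.
\begin{itemize}
\item[(a)] Every Leray-Hopf solution with $\|u_0-U\|\le c\min(\Omega R^{-5},\Omega^{1/2})$ satisfies
\[
\|u(t)-U\|\le Ce^{-\beta t}\|u_0-U\|,\qquad t\ge0 .
\]
All solutions of the equations linearized at $U$ decay in the same way.
\item[(b)] If $R\le c\Omega^{1/8}$, then every Leray-Hopf solution, whatever its initial value, satisfies $\|u(t)-U\|=O(e^{-\beta t})$ as $t\to\infty$.
\end{itemize}
\end{theorem}
\begin{proof}
Choose $\kappa_1>0$ so that the bound in Proposition \ref{pro:prod} is at most $\frac14(\cN^2+M^2)$ whenever $Rh\le\kappa_1$. Let $h=\min(\kappa_1/R,\ell^{2/5})$. For small $c$ we have $h\ge\ell$.

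(a) For small $c$, the perturbation $w=u-U$ satisfies $\|w(0)\|\le\Omega h^5/2$. The function
\[
e(t)=\|w(0)\|^2+2\int_0^t\big[(w\cdot\nabla w|U)-\|\nabla w\|^2\big]dt'
\]
is continuous, and $e(t)\ge\|w(t)\|^2$ by \eqref{energy}. As long as $\max_{[0,t]}e\le\Omega^2h^{10}$, Proposition \ref{pro:prod} gives
\[
e(t)+\int_0^t\|\nabla w\|^2dt'\le\|w(0)\|^2+\tfrac12\max_{[0,t]}e .
\]
Thus $e\le2\|w(0)\|^2\le\Omega^2h^{10}/2$, and by continuity this holds for all times.

We may now repeat the estimate from any $t_0$ for which \eqref{energy} holds. The result is
\[
\sup_{t\ge t_0}\|w(t)\|^2\le2\|w(t_0)\|^2,\qquad\int_{t_0}^\infty\|\nabla w\|^2dt\le2\|w(t_0)\|^2 .
\]
By Poincar\'e's inequality, $y(t)=\int_t^\infty\|w\|^2dt'$ satisfies $y(0)\lesssim\|w(0)\|^2$, and $y\le-Cy'$ almost everywhere. Hence $y$ decays exponentially. Finally, $\|w(t)\|^2\le2y(t-1)$ for $t\ge1$. For the linearized equations the last term of \eqref{I} is absent, and no restriction on $M$ is needed.

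(b) We use \eqref{LH} with $Y=U_*$. By \eqref{Ustar}, the field $v=u-U_*$ satisfies
\[
\int_0^t\|\nabla v\|^2dt'\le\|v(0)\|^2+Ct(R/\ell)^2 .
\]
Taking $t$ large, we find a time $t_0$ at which \eqref{LH} holds and
\[
\|u(t_0)-U\|\le\|v(t_0)\|+\|U_0\|\lesssim R/\ell .
\]
If $R\le c\Omega^{1/8}$, then $R/\ell\le c\Omega^{3/8}$, while $h\ge\Omega^{-1/8}$ and so $\Omega h^5\ge\Omega^{3/8}$. For small $c$ the proof of (a) applies from $t_0$ on.
\end{proof}

\subsection{Optimality of the exponent}\label{sub:inst}
\begin{theorem}\label{thm:unstable}
Let $D=\{r<2,\ 0<z<1\}$. There are $c,C>0$ such that for every large $\Omega$ there is an admissible $\varpi$ of size $C\Omega^{1/4}$, with $\varpi_1=0$, for which \eqref{NS} has a linearly unstable axisymmetric equilibrium. More precisely, the linearized equations have a nonzero solution $e^{\lambda t}w$ with $\operatorname{Re}\lambda\ge c\Omega^{1/2}$.
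\end{theorem}
\begin{proof}
Let the profile $G$, the operators $\cR(\mu)$, the disc $\mathbb D$ and the point $\mu_1$ be as in Lemma \ref{lem:Ray}. For large $L$ and $\Omega\ge e^L$ we set
\[
\varrho=L\ell,\qquad\sigma=L^{1/2}/\delta,\qquad\xi=(r-1)/\varrho,\qquad\varpi_0=\sigma\varrho\,G(\xi).
\]
These data are admissible of size $CL^{3/2}\Omega^{1/4}$. On the other hand, $\delta|\Delta B|\lesssim L^{-1/2}/\ell$, and $B$ is supported near $r=1$. Hence Proposition \ref{pro:exist} applies with $R=CL^{-1/2}/\ell$. It yields an equilibrium $U=B+Z$, and by Lemma \ref{lem:form}
\begin{equation}\label{Zsmall}
\|Z\otimes w\|\lesssim L^{-1/2}(\ell^{-1}\|w\|+\|\nabla w\|),\qquad w\in V.
\end{equation}

Let $m$ be the integer part of $1/\varrho$. We work with complex fields whose cylindrical components depend on $\vartheta$ through the factor $e^{im\vartheta}$. For such $w\in V$ and $f\in L_2$, the resolvent problem at $\lambda=\sigma\mu$ is
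\begin{equation}\label{res}
\begin{aligned}
&\big((\sigma\mu+im\varpi_0)w+(\Omega+2\varpi_0)Jw+r\varpi_0'w_re_\vartheta\,\big|\,\phi\big)\\
&\qquad+(\nabla w-Z\otimes w-w\otimes Z|\nabla\phi)=\sigma(f|\phi),\qquad\phi\in V.
\end{aligned}
\end{equation}
This is a Fredholm problem of index zero. We claim that for all large $L$ and all $\Omega\ge e^L$ it has an eigenvalue $\mu\in\mathbb D$. Fixing $L$ then proves the theorem.

Suppose that the claim fails along a sequence with $L\to\infty$ and $\Omega\ge e^L$. Along this sequence, consider solutions of \eqref{res} with $\|w\|$ and $\|f\|$ bounded and with $\mu\in\mathbb D$ convergent.

(i) Taking $\phi=w$ and real parts, and using \eqref{Zsmall}, we get
\begin{equation}\label{res-en}
\|w\|^2+\sigma^{-1}\|\nabla w\|^2\lesssim\|f\|^2+\|w_r\|^2_{L_2(\operatorname{supp}\varpi_0)} .
\end{equation}
In particular $\|\nabla w\|+\|Z\otimes w\|=O(\sigma^{1/2})$.

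(ii) Let $\langle w\rangle=\int_0^1w\,dz$. We show that $\|w-\langle w\rangle\|\to0$. The field $\theta=\int_0^z(w-\langle w\rangle)\,dz$ lies in $H^1_0(D)$, and $\|\nabla\theta\|=O(\sigma^{1/2})$. Let $s=\ell^{3/2}$ and choose $\chi_s$ as the product of a function of $r$ and a function of $z$. Then $\partial_z\chi_s$ is supported near the lids, and $\|\theta\partial_z\chi_s\|\lesssim\|\partial_z\theta\|=O(1)$. Since $\|w-\chi_s(\rho_s*w)\|+\|w\|_{L_2(d\le5s)}\lesssim s\|\nabla w\|$,
\[
(w|\partial_zS_s\theta)=\big(\rho_s*w\,\big|\,\chi_s\partial_z\theta+\theta\partial_z\chi_s\big)=\|w-\langle w\rangle\|^2+O(s\sigma^{1/2}).
\]
By \eqref{curl} and \eqref{res} with $\phi=\curl S_s\theta$, the left side is $O(\eps\sigma^{3/2}+\eps\sigma/s)$. All these errors are $O(L\ell^{1/2})$ and tend to zero.

(iii) We omit the factor $e^{im\vartheta}$ and regard $(2\pi\varrho)^{1/2}(w_r,w_\vartheta)$ as a function of $(\xi,z)$. The mean satisfies
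\[
\partial_\xi(r\langle w_r\rangle)+im\varrho\langle w_\vartheta\rangle=0,
\]
and $m\varrho\to1$. By (ii), a subsequence of these functions converges weakly in $L_{2,loc}(\R\times[0,1])$ to $(-i\psi,\psi')$ for some $\psi\in H^1(\R)$. By Rellich's theorem the first component converges strongly.

For $\varphi\in C_c^\infty(\R)$ let $\Psi_\varphi=(\varrho/2\pi)^{1/2}\varphi(\xi)e^{im\vartheta}$. We test \eqref{res} with $\phi=\chi J\nabla\Psi_\varphi\in V$, where $\chi=\chi(z)$ is a cutoff at distance $\delta$ from the lids. We have $\|\nabla\phi\|=O(1/\ell)$. Since $(w|\nabla\Psi_\varphi)=0$,
\[
\Omega|(Jw|\phi)|=\Omega|((1-\chi)w|\nabla\Psi_\varphi)|=O(\Omega\delta^{3/2}\|\nabla w\|)=O(\sigma^{1/2}/\ell).
\]
Now $\sigma^{1/2}/\ell=L^{-1/4}\sigma$. After division by $\sigma$, the terms of \eqref{res} containing $J$ or $\nabla\phi$ therefore tend to zero. The remaining terms give
\begin{equation}\label{limit}
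\langle\cR(\lim\mu)\psi,\varphi\rangle=\lim\,(f|J\nabla\Psi_\varphi).
\end{equation}

(iv) Suppose that $\mu\in\partial\mathbb D$ and $\|f\|\to0$. Then $\psi=0$ by \eqref{limit}, and so $\|w\|\to0$ by \eqref{res-en}. It follows that the solution operators $f\mapsto w$ are bounded in $L_2$, uniformly on $\partial\mathbb D$ and along the sequence. By assumption they are holomorphic on $\mathbb D$, so the same bound holds at $\mu_1$.

Take $\mu=\mu_1$ and $f=J\nabla\Psi_{\varphi_0}$ with $\varphi_0\in C_c^\infty(\R)$. Then \eqref{limit} shows that $\varphi_0-\varphi_0''$ lies in the range of $\cR(\mu_1)$. These functions are dense in $H^{-1}(\R)$, whereas the range is a proper closed subspace. This contradiction proves the claim.
\end{proof}

\subsection{Examples}
\begin{example}
(a) \emph{Spherical Couette flow.} Let $D=\{r_1<|x|<1\}$, with $\varpi=\pm R$ on the inner sphere and $\varpi=0$ on the outer one. Fix $r_2\in(r_1,1)$. Let $\varpi_0$ be $\pm R$ times a fixed smooth cutoff that equals $1$ for $r\le r_1$ and $0$ for $r\ge r_2$. Then $\varpi-\varpi_0$ vanishes on $\partial D$ outside the two caps $\Gamma=\{|x|=1,\ r\le r_2\}$, so $\varpi$ is admissible of size $CR$. The steady flow is therefore unique and stable for $\Ro\le cE^{3/4}$, and globally attracting for $\Ro\le cE^{7/8}$. The equatorial layers and the tangent cylinder need no separate treatment.

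(b) \emph{Split discs.} In a cylinder, let central discs of the two lids turn at arbitrary relative rates of size at most $R$. If the jumps at their edges are smoothed over a width $\delta$, the data are admissible with $\varpi_0=0$.

(c) \emph{Taylor-Couette flow with end plates.} In an annular tank, the two cylinders may turn at arbitrary relative rates of size at most $R$. The end plates may follow any profile $\varpi_0(r)$ that joins these rates and satisfies \eqref{adm}.
\end{example}

\begin{remark}
Theorem \ref{thm:unstable} shows that $3/4$ is the best exponent for stability that is valid for all containers and admissible data. A particular configuration may stay stable longer, and the computations in \cite{Hol,SC} suggest that this happens for spherical walls. We do not claim that the exponent $7/8$ is optimal. Between $E^{7/8}$ and $E^{3/4}$ we have excluded other equilibria, but not time-dependent motions far from $U$.
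\end{remark}

\appendix
\section{}
We prove the two auxiliary results used above.

\begin{lemma}\label{lem:smooth}
The estimates \eqref{smooth} hold for $\theta\in W^{1,1}_0(D)$. On $\{d>10s\}$ the first of them holds for every $\theta\in W^{1,1}(D)$.
\end{lemma}
\begin{proof}
Let $\mathcal B=B(x,10s)$, and let $\theta_F$ be the mean of $\theta$ over a set $F\subset\mathcal B$ with $|F|\ge cs^3$. By \cite[Lemma 7.16]{GT},
\[
|\theta(y)-\theta_F|\lesssim\int_{\mathcal B}|\nabla\theta(y')|\,|y-y'|^{-2}dy'
\]
at Lebesgue points $y\in\mathcal B$. Taking $y=x$, and also averaging over $y$, we get
\begin{equation}\label{GT}
|\theta(x)-\theta_F|+\frac1{|\mathcal B|}\int_{\mathcal B}|\theta-\theta_F|\,dy\lesssim sK_s\nabla\theta(x).
\end{equation}
If $d(x)>5s$, take $F=\mathcal B$. Then $S_s\theta=\theta_F+\rho_s*(\theta-\theta_F)$ near $x$, and the claim follows. If $d(x)\le5s$, take $F=\mathcal B\setminus D$. This set has measure at least $cs^3$ because $D$ is Lipschitz, and $\theta_F=0$. Hence \eqref{GT} bounds $|\theta(x)|$ and each $s^j|\nabla^jS_s\theta(x)|$, $0\le j\le3$.
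\end{proof}

For a real Lipschitz function $G$ with compact support, the Rayleigh operator $\cR(\mu):H^1(\R)\to H^{-1}(\R)$ is defined by
\[
\langle\cR(\mu)\psi,\varphi\rangle=\int_\R\big[(\mu+iG)(\psi'\bar\varphi'+\psi\bar\varphi)-iG'\psi\bar\varphi'\big]d\xi .
\]
For $\operatorname{Re}\mu>0$ it is a compact perturbation of a coercive operator, and hence Fredholm of index zero.

\begin{lemma}\label{lem:Ray}
There are a real $G\in C_c^\infty(\R)$, a closed disc $\mathbb D\subset\{\operatorname{Re}\mu>0\}$ and $\mu_1\in\mathbb D$ such that $\cR(\mu)$ is invertible on $\partial\mathbb D$, but not at $\mu_1$.
\end{lemma}
\begin{proof}
First let $G=(1-|\xi|)_+$ and $\mu=-ik$. The equation $\cR(\mu)\psi=0$ reads $(G-k)(\psi''-\psi)=G''\psi$. It is solved by $\psi=pe^{-|\xi|}+e^{-|\xi-1|}+e^{-|\xi+1|}$ provided that
\[
-kp=2/e,\qquad2k=p/e+1+e^{-2}.
\]
Eliminating $p$ gives $2k^2-(1+e^{-2})k+2e^{-2}=0$. The discriminant is negative, so one root has $\operatorname{Re}\mu=\operatorname{Im}k>0$.

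The operator $\cR(\mu)$ is coercive for large $\operatorname{Re}\mu$. By the analytic Fredholm theorem, it is invertible on the boundary of a small disc $\mathbb D$ centered at the value just found.

The operator depends continuously on $G\in H^1(\R)$. For mollifications of $G$ at sufficiently small scales, the inverses thus exist on $\partial\mathbb D$ and are uniformly bounded there. If they existed on all of $\mathbb D$ along a sequence of scales tending to zero, the maximum principle would bound them at the center. This is impossible, since the limit operator has a kernel there.
\end{proof}

\end{document}
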